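\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{assu}[prop]{Assumption}

\def\CC{\mathbb{C}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}\def\PP{\mathbb{P}}\def\TT{\mathbb{T}}
\def\sO{\mathcal{O}}\def\cH{\mathcal{H}}\def\cK{\mathcal{K}}\def\cP{\mathcal{P}}\def\cR{\mathcal{R}}
\def\fB{\mathfrak{B}}\def\fC{\mathfrak{C}}\def\fD{\mathfrak{D}}\def\fE{\mathfrak{E}}
\def\fM{\mathfrak{M}}\def\fh{\mathfrak{h}}
\def\bM{\overline{M}}\def\rmgn{\overline{M}_{g,n}}
\def\ulog{^{\mathrm{log}}}\def\urig{^{\mathrm{rig}}}\def\KL{^{\mathrm{KL}}}
\def\vloc{^{\mathrm{vir}}_{\mathrm{loc}}}
\def\loc{\mathrm{loc}}\def\st{\mathrm{st}}\def\re{\mathrm{Re}\,}
\def\lra{\longrightarrow}
\def\beq{\begin{equation}}\def\eeq{\end{equation}}

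\title{Chow motives for quantum singularity theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every gauged linear sigma model, we construct algebraic virtual cycles that form a cohomological field theory in Chow motives, broad sectors included. For a quasi-homogeneous singularity, its realization is the Fan-Jarvis-Ruan-Witten theory as constructed by Kiem and Li. Using the Hodge conjecture for CM abelian varieties, we deduce that all the classes of this theory are algebraic.
\end{abstract}
\maketitle

\section{Introduction}\label{S1}

In this paper, we show that the Fan-Jarvis-Ruan-Witten (FJRW) theory comes from algebraic cycles which satisfy the axioms of a cohomological field theory modulo rational equivalence. The construction covers all sectors and extends to all gauged linear sigma models (GLSMs).

\subsection{Background and motivation}
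Let $w$ be a nondegenerate quasi-homogeneous polynomial on $\CC^N$. Let $G$ be a finite group of diagonal symmetries of $w$ containing the grading element $J$. Fan, Jarvis and Ruan \cite{FJR} attached to $(w,G)$ a cohomological field theory with state space
\beq\label{state}\cH=\bigoplus_{\gamma\in G}\cH_\gamma,\qquad \cH_\gamma=H^{N_\gamma}(\CC^{N_\gamma},w_\gamma^\infty)^G.\eeq
Here $w_\gamma$ is the restriction of $w$ to the fixed space $\CC^{N_\gamma}$ of $\gamma$, and $w_\gamma^\infty=\{\re w_\gamma\gg0\}$. Their method is analytic. Algebraic constructions are due to Polishchuk and Vaintrob \cite{PV}, to Chang, Li and Li \cite{CLL} in the narrow sectors, and to Kiem and Li \cite{KLq}. We write
\[\Omega\KL_{g,n}:\cH^{\otimes n}\lra H^*(\rmgn)\]
for the maps of \cite{KLq} and call their values the \emph{FJRW classes}.

Chang, Kiem and Li proved in \cite[Theorem 5.1]{CKL} that $\Omega\KL_{g,n}$ is an integral transformation with an algebraic kernel. Their kernel lives over the blowup of the hypersurface $w_{\gamma_1}\boxplus\cdots\boxplus w_{\gamma_n}=0$. Three questions remain. First, this hypersurface is not a product of $n$ factors, and the gluing axioms are obtained only after passing to cohomology. In Gromov-Witten theory they hold for Chow motives \cite{KM,BM,Beh}, and one may ask for the same here. Second, the blowup uses the isolated singularity, and one would like to treat the other phases of a GLSM. Third, broad insertions are usually transcendental, so an algebraic kernel does not tell us whether the FJRW classes are algebraic.

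GLSM invariants were defined in \cite{FJRg} for insertions of compact type, and in \cite{CFGKS,KLq} for certain models with broad insertions. Favero and Kim \cite{FK} constructed a cohomological field theory for general GLSMs in twisted Hodge cohomology. The work closest to ours is that of Cao and Zhao \cite{CZ} and of Kiem and Park \cite{KP}, who define virtual pullbacks on the Chow groups of the zero locus of $w\boxplus\cdots\boxplus w$. Cao and Zhao also prove a gluing formula in which the antidiagonal is inserted at the node. They split the antidiagonal into a sum of products in two special settings, and in cohomology.

The goal of this paper is to answer the three questions above.

\subsection{Construction of motives by decomposing the antidiagonal}
Let $I$ be the rigidified inertia stack of the target of a GLSM, and let $Z\subset I$ be the zero locus of $w$. Choose a smooth projective $P$ and an open $U\subset P$ with a proper surjection $U\to Z$. By requiring each marking to lift to $U$, we obtain a cosection localized virtual cycle and hence a kernel
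\[\cK_{g,n,\beta}\in A_*(P^n\times\rmgn).\]
The main observation is that the $\CC^*$-action moves the antidiagonal into $Z\times Z$, up to a cycle cut out by $w\boxplus w$ (Lemma \ref{diag}). Cosection localized pullbacks annihilate all cycles of the latter kind (Proposition \ref{rules}). This gives us a projector on $P$, whose image $\fh$ is a self-dual Chow motive. We prove the following.

\begin{enumerate}
\item[(A)] For every GLSM in the sense of \cite{FJRg} and every stability allowed there, the kernels define morphisms of Chow motives
\[\Omega_{g,n,\beta}:\fh^{\otimes n}\lra M(\rmgn)\]
which satisfy the symmetry and both gluing axioms (Theorem \ref{main}). The unit axioms hold under Assumption \ref{unit}, which covers the FJRW theory. The realization of $\fh$ is the whole vanishing cycle cohomology of $(I,w)$ (Theorem \ref{betti}).
\item[(B)] For a singularity $(w,G)$, the realization of $\Omega_{g,n}$ is $\Omega\KL_{g,n}$, up to an explicit normalizing factor (Theorem \ref{compare}).
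\item[(C)] For every $(w,G)$ and all $v_1,\dots,v_n\in\cH$, the class $\Omega\KL_{g,n}(v_1,\dots,v_n)$ is the class of an algebraic cycle on $\rmgn$ (Theorem \ref{alg}).
\end{enumerate}

Statement (C) uses the Hodge conjecture for CM abelian varieties, proved in the recent preprint \cite{OAI}. Statements (A) and (B) do not depend on it. We do not compare the realization of $\Omega$ with the theory of \cite{FK}. Nor do we know whether the cycles in (C) can always be chosen to satisfy the gluing axioms with the vector space $\cH$ in place of $\fh$. Corollary \ref{tate} proves this for invertible polynomials with the maximal group.

\subsection{Layout}
In \S\ref{S2}, we review LG quasimaps and their cosections. In \S\ref{S3}, we establish rules for localized pullbacks and define the kernels. In \S\ref{S4}, we construct $\fh$ and verify the axioms. In \S\ref{S5}, we compute the realization and compare it with \cite{KLq,CKL}. In \S\ref{S6}, we prove the algebraicity.

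\subsection{Notation and convention}
We work over $\CC$. Deligne-Mumford stacks are separated and of finite type, except for deformation spaces. Chow groups $A_*$ (cf.~\cite{Kr}), cohomology $H^*$ and Borel-Moore homology $H_*$ have rational coefficients. For a section $s$ of a vector bundle, in particular for a function, $s^!$ is the Gysin map to the zero locus.

A \emph{projective orbifold} is a smooth proper Deligne-Mumford stack $P$ with projective coarse space. It has a Chow motive $M(P)$ by \cite{To}. We use covariant motives and suppress Tate twists, so a morphism $M(P)\to M(P')$ is a class in $A_*(P\times P')$. By Manin's identity principle, a morphism is determined by the maps $A_*(P\times T)\to A_*(P'\times T)$ for all projective orbifolds $T$.

\section{LG quasimaps and curve counting}\label{S2}

In this section, we review the moduli spaces of \cite{FJRg} and record the property of their cosections that we need.

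\subsection{Gauged linear sigma models}
A GLSM consists of the following data:
\begin{enumerate}
\item a vector space $V$, a reductive group $G\subset GL(V)$ and a character $\theta$ with $V^{ss}(\theta)=V^s(\theta)\neq\emptyset$;
\item a subgroup $\CC^*_R\subset GL(V)$ commuting with $G$, with $G\cap\CC^*_R=\mu_d=\langle J\rangle$;
\item a $G$-invariant polynomial $w$ of $\CC^*_R$-weight $d$, whose critical locus in $Y=[V^{ss}/G]$ is proper.
\end{enumerate}
Let $\hat G=G\cdot\CC^*_R$, and let $\chi:\hat G\to\CC^*$ be the character with kernel $G$ which has weight $d$ on $\CC^*_R$. We fix $\epsilon\in\QQ_{>0}\cup\{0+,\infty\}$ and a rational character $\vartheta$ of $\hat G$ lifting $\theta$. Unless $\epsilon=0+$, the lift must be good, i.e.\ $V^{ss}(\vartheta)=V^{ss}(\theta)$. A singularity $(w,G)$ is a GLSM with $G$ finite and $\vartheta$ trivial.

Let $I$ be the rigidified cyclotomic inertia stack of $Y$ (cf.~\cite[\S3]{AGV}). It is a smooth Deligne-Mumford stack which parametrizes representable maps from $\mu_r$-gerbes to $Y$. We view $r$ as a locally constant function on $I$. The group $\CC^*=\hat G/G$ acts on $I$ with $w(\lambda y)=\lambda w(y)$. Let $\iota$ be the inversion of the band composed with the action of $-1$. Then $\iota^2\cong\mathrm{id}$ and $\iota^*w=-w$. We write
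\[Z=w^{-1}(0)\subset I,\qquad f_n=w\boxplus\cdots\boxplus w:I^n\to\CC,\qquad Z_n=f_n^{-1}(0)\supset Z^n.\]

The critical locus $K$ of $w$ on $I$ lies in $Z$ by homogeneity. It is proper, since it lies over the critical locus in $Y$ by the invariance of $dw$ under stabilizers. The \emph{state space} is the cohomology of the sheaf of vanishing cycles,
\beq\label{van}\cH=\varinjlim_{W\supset K}H^*\bigl(W,W\cap\{\re w>0\}\bigr),\eeq
where $W$ runs over the open neighborhoods of $K$ in $I$. For a singularity $(w,G)$, this is \eqref{state}.

The following will be used only for the unit axioms. It holds for every singularity $(w,G)$.

\begin{assu}\label{unit}
We have $\epsilon=\infty$, the character $\vartheta$ is trivial on $\CC^*_R$, and the weights of $\CC^*_R$ on $V$ lie in $[0,d]$.
\end{assu}

\subsection{Moduli of LG quasimaps}
Let $\fM_{g,n}$ be the smooth stack of prestable twisted curves $(C,\Sigma_1,\dots,\Sigma_n)$, and put $\Sigma=\sum_j\Sigma_j$ and $\omega\ulog_C=\omega_C(\Sigma)$. An \emph{LG quasimap} is such a curve with a representable $\hat G$-bundle $\cP$, an isomorphism $\chi_*\cP\cong\omega\ulog_C$, and a section $x$ of $V_\cP=\cP\times_{\hat G}V$. The section must be semistable outside finitely many points, which are neither nodes nor markings. The degree $\beta$ is that of the induced $\hat G/\CC^*_R$-bundle. Stability means that $\omega\ulog_C\otimes(\vartheta_*\cP)^\epsilon$ is ample and that the base points have length at most $1/\epsilon$.

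\begin{theo}\label{moduli}\cite[Theorem 1.1.1 and \S5]{FJRg}
The stack $X_{g,n,\beta}$ of stable LG quasimaps is a separated Deligne-Mumford stack of finite type. The closed substack $S_{g,n,\beta}$ on which $x$ lands in the critical locus of $w$ is proper.
\end{theo}

The residue trivializes $\omega\ulog_C|_{\Sigma_j}$, so $x|_{\Sigma_j}$ is a point of $I$. We thus have morphisms
\beq\label{ev}\varphi:X_{g,n,\beta}\lra\fM_{g,n}\times I^n,\qquad\st:X_{g,n,\beta}\lra\rmgn,\eeq
the second for $2g-2+n>0$.

\subsection{Cosections}
Let $\varphi:X\to\fB$ be a morphism from a Deligne-Mumford stack to an algebraic stack. Let $f$ be a function on $\fB$ with $\varphi^*f=0$. Locally, embed $X$ with ideal $\mathcal I$ in a scheme $M$ smooth over $\fB$. The class of $f$ in $\mathcal I/\mathcal I^2$ is a function on the normal cone $C_{X/M}$. It descends to a function $\bar f$ on the intrinsic normal cone $\fC_{X/\fB}=[C_{X/M}/T_{M/\fB}]$ of \cite{BF}.

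\begin{defi}\label{LG}
We call $\varphi$ an \emph{LG morphism for $f$} if it is equipped with a perfect obstruction theory $\fC_{X/\fB}\subset\fE=[E_1/E_0]$, where $E_0$ and $E_1$ are vector bundles on $X$, and with a cosection $\sigma:\fE\to\sO_X$ such that $\sigma|_{\fC_{X/\fB}}=\bar f$. We denote the zero locus of $\sigma$ by $S\subset X$.
\end{defi}

This is a classical form of the locked $1$-forms in \cite{KP}. LG morphisms are preserved by base change. A fiber product of LG morphisms for $f$ and $f'$ is an LG morphism for $f+f'$.

If $X$ and $\fB$ are smooth, we may take $\fE=\fC_{X/\fB}$, and then $\sigma=\bar f$ is the only choice. In this way the \emph{antidiagonal}
\[\delta=(\mathrm{id},\iota):I\lra I\times I\]
is an LG morphism for $f_2$, with $\fE=T_I$, $\sigma=dw$ and $S=K$.

\begin{prop}\label{cosec}
The morphism $\varphi$ in \eqref{ev} is an LG morphism for $f_n$, and the zero locus of its cosection is $S_{g,n,\beta}$.
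\end{prop}
\begin{proof}
Let $\pi$ be the universal curve and let $\TT=[\mathfrak g_\cP\to V_\cP]$ be the pullback of the tangent complex of $[V/\hat G]\to B\CC^*$. The stack $X=X_{g,n,\beta}$ is the truncation of an open substack $\mathbf X$ of the derived stack of maps $C\to[V/\hat G]$ over $B\CC^*$. The tangent complex of $\mathbf X$ over $\fM_{g,n}$ is $R\pi_*\TT$, and $T_{I^n}$ pulls back to $R\pi_*(\TT|_\Sigma)$. So the tangent complex over $\fM_{g,n}\times I^n$ is $R\pi_*\TT(-\Sigma)$, and it gives an obstruction theory by \cite[\S1]{STV}.

The map $\mathfrak g_\cP\to V_\cP$ is injective on each fiber of $\pi$, so $\TT$ is a sheaf flat over $X$. The coarse universal curve is projective over $X$ by stability. Hence $R\pi_*\TT(-\Sigma)$ has a global resolution $[E_0\to E_1]$ as in \cite[Proposition 5]{Beh}. As in \cite{CLL,FJRg}, we define
\[\sigma:R^1\pi_*\TT(-\Sigma)\xrightarrow{\ dw\ }R^1\pi_*\omega_C\xrightarrow{\ \mathrm{tr}\ }\sO_X.\]
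By Serre duality, $\sigma$ vanishes at a point if and only if $dw(x)=0$ on $C$.

The section $w(x)$ defines a morphism from $\mathbf X$ to the derived total space of $R\pi_*\omega\ulog_C$, which maps to $\fM_{g,n}\times\CC^n$ by residues. By the residue theorem, the composite $\sO^{\oplus n}\to R\pi_*\omega_C[1]\to\sO$ of the connecting map and the trace is the sum. (This fixes the sign of the trace.) We obtain a commutative square
\[\begin{array}{ccc}\mathbf X&\lra&\{0\}\\ \downarrow&&\downarrow\\ \fM_{g,n}\times I^n&\xrightarrow{\ f_n\ }&\CC\end{array}\]
whose derivative on the relative tangent complexes is $\sigma$. The truncated square induces $\bar f_n$ on the normal cones. Functoriality of the cotangent complex now gives $\sigma|_{\fC}=\bar f_n$.
\end{proof}

\section{Algebraic virtual cycles for GLSMs}\label{S3}

In this section, we prove five rules for cosection localized pullbacks and then define the kernels.

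\subsection{Localized Gysin maps}
Let $E$ be a vector bundle on a Deligne-Mumford stack $W$, with a section $s$ and a cosection $\sigma$. Let $S$ be their common zero locus. When $\sigma\circ s=0$, the construction in \cite[\S2]{KLc} gives us $s^!_\sigma:A_*(W)\to A_*(S)$, which commutes with proper pushforwards. Call $\sigma$ \emph{divisorial} if $\sigma=t\sigma_0$, where $t$ is a section of a line bundle $L$ and $\sigma_0:E\to L^\vee$ is surjective. If moreover $\sigma_0\circ s=0$, then $s$ is a section $s_F$ of $F=\ker\sigma_0$. We have
\beq\label{two}s^!_\sigma=s^!\ \text{ if }\sigma=0,\qquad s^!_\sigma=-t^!s_F^!\ \text{ if }\sigma=t\sigma_0,\ \sigma_0\circ s=0.\eeq

By blowing up, every cycle is a combination of pushforwards from varieties on which one of these cases occurs. Both cases persist under base change. Hence $s^!_\sigma$ commutes with flat pullbacks, Gysin maps and specializations, because the ordinary Gysin maps do.

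\begin{lemm}\label{koszul}
\begin{enumerate}
\item For arbitrary $f=\sigma\circ s$, we have $s^!_\sigma\circ f^!=0$.
\item If $\sigma_i\circ s_i=0$ for $i=1,2$, then $(s_1\oplus s_2)^!_{\sigma_1+\sigma_2}=(s_1)^!_{\sigma_1}(s_2)^!_{\sigma_2}$.
\item Suppose $\sigma\circ s=0$, and let $\sigma^*$ be the section of $E$ adjoint to $\sigma$ for a Hermitian metric. Then the cycle class map takes $s^!_\sigma$ to the cap product with the Euler class $e(E,s-\sigma^*)\in H^*_S(W)$.
\end{enumerate}
\end{lemm}
\begin{proof}
It suffices to evaluate on $[W]$, where $W$ is a variety and each cosection is zero or divisorial with $t\ne0$.

(1) If $\sigma=0$, then $f=0$ and $f^!=c_1(\sO)=0$. Otherwise $f=tv$ with $v=\sigma_0\circ s$, so $f^![W]=t^![W]+v^![W]$. By \eqref{two},
\[s^!_\sigma t^![W]=t^!s^![W],\qquad s^!_\sigma v^![W]=-t^!s_F^!v^![W]=-t^!s^![W].\]

(2) If one cosection is zero, this is immediate from \eqref{two}. Otherwise, after a blowup, $(t_1,t_2)$ is the image of a section $t$ of a line subbundle $L\subset L_1\oplus L_2$. Let $L'$ be the quotient bundle. Then $\sigma_1+\sigma_2$ is divisorial, and its bundle $F$ is an extension of $L'^\vee$ by $F_1\oplus F_2$. The left side of (2) is therefore
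\[-t^!c_1(L'^\vee)s_{F_1}^!s_{F_2}^!=t_1^!t_2^!s_{F_1}^!s_{F_2}^!,\]
which is the right side.

(3) The section $s-\sigma^*$ vanishes only on $S$, since $\sigma(s-\sigma^*)=-|\sigma|^2$. The case $\sigma=0$ is clear. In the divisorial case, $\sigma^*$ is a section of $F^\perp$ which corresponds to $t$ under an antilinear isomorphism $L\to F^\perp$. Hence
\beq\label{euler}e(E,s-\sigma^*)=-e(L,t)\cup e(F,s_F),\eeq
and (3) follows from \eqref{two}.
\end{proof}

The description (3) by a topological Euler class goes back to \cite{CLL}.

\subsection{Localized pullbacks}
Let $\varphi:X\to\fB$ be an LG morphism for $f$. Let $T\to\fB$ be a morphism such that $X_T=X\times_\fB T$ is Deligne-Mumford. If $f|_T=0$, then $\sigma$ vanishes on the preimage $C\subset E_1|_{X_T}$ of $\fC_{X_T/T}$. Following \cite{Man} and \cite[Definition 2.8]{CKLt}, we define
\[\varphi^!_\sigma:A_*(T)\xrightarrow{\ \mathrm{sp}\ }A_*(\fC_{X_T/T})\lra A_*(C)\xrightarrow{\ s^!_\sigma\ }A_*(S_T).\]
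Here the middle arrow is the flat pullback and $s$ is the tautological section of $E_1$ on $C$. The specialization $\mathrm{sp}$ is computed on the deformation space $z:\mathcal M\to\CC$, whose special fiber is $\fC_{X_T/T}$ and whose other fibers are $T$. Namely $\mathrm{sp}(\xi)=z^!\tilde\xi$, where $\tilde\xi$ is any extension of $\xi\times[\CC^*]$ to $\mathcal M$.

The map $\varphi^!_\sigma$ does not depend on the resolution of $\fE$ (cf.~\cite[\S3]{KLc}). It commutes with proper pushforwards, flat pullbacks and Gysin maps, since each of its three factors does.

\begin{prop}\label{rules}
\begin{enumerate}
\item For every $T\to\fB$, we have $\varphi^!_\sigma\circ f^!=0$ on $A_*(T)$.
\item Let $\varphi_1,\varphi_2$ be LG morphisms to $\fB$ whose functions both vanish on $T$. Then $(\varphi_1\times_\fB\varphi_2)^!_{\sigma_1+\sigma_2}=(\varphi_1)^!_{\sigma_1}(\varphi_2)^!_{\sigma_2}$ on $A_*(T)$.
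\item Let $q:\fB'\to\fB$ be smooth and of Deligne-Mumford type, and let $\varphi':X\to\fB'$ be an LG morphism for $q^*f$. Then $\varphi=q\varphi'$ with $\fE=[\fE'/T_q]$ is an LG morphism for $f$, and $\varphi^!_\sigma=\varphi'^{\,!}_{\sigma'}\,q^*$.
\item Suppose $X=s^{-1}(0)\subset M$ with $q:M\to\fB$ smooth, and that the LG structure is induced by $(E,s,\sigma)$ on $M$ with $\sigma\circ s=q^*f$. Then $\varphi^!_\sigma=s^!_\sigma q^*$.
\item Let $\varphi:X\to\fB\times I$ be an LG morphism for $f\boxplus w$, and let $(b,a):T\to\fB\times I$ land in the zero locus of $f\boxplus w$. Map $I\times T$ to $\fB\times I^3$ by $(y,t)\mapsto(b(t),y,\iota y,a(t))$. Then
\[(\varphi\times\delta)^!_{\sigma+dw}([I]\times\xi)=\varphi^!_\sigma(\xi)\quad\text{for }\xi\in A_*(T).\]
\end{enumerate}
\end{prop}
\begin{proof}
(1) The function $\tilde f=f/z$ is regular on $\mathcal M$ and restricts to $\bar f=\sigma$ at $z=0$. The deformation space for $T_0=\{f=0\}\subset T$ is closed in $\{\tilde f=0\}$ and agrees with it over $z\ne0$. As $\tilde f^!\tilde\xi$ extends $f^!\xi\times[\CC^*]$, we find
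\[\mathrm{sp}(f^!\xi)=z^!\tilde f^!\tilde\xi=\tilde f^!z^!\tilde\xi=\bar f^!\,\mathrm{sp}(\xi)\]
on $\fC_{X_T/T}\cap\{\bar f=0\}$. Now apply Lemma \ref{koszul} (1) to the preimage of $\fC_{X_T/T}$ in $E_1$.

(2) We use the double deformation as in \cite{KKP}. Extend $\xi\times[(\CC^*)^2]$ to a class $\tilde\xi$ on $\mathcal M_1\times_T\mathcal M_2$. Then $z_1^!z_2^!\tilde\xi=\mathrm{sp}_1\mathrm{sp}_2(\xi)$ on $\fC_1\times_T\fC_2$. This class also equals $z_1^!(z_1-z_2)^!\tilde\xi$. The deformation space of the fiber product is closed in $\{z_1=z_2\}$ and agrees with it over $z_1\neq0$. So the latter class is the specialization of $\xi$ for the fiber product. Apply Lemma \ref{koszul} (2) and commute $(s_2)^!_{\sigma_2}$ with $\mathrm{sp}_1$.

(3) The cone $\fC_{X/\fB'}$ is the preimage of $\fC_{X/\fB}$ under the $T_q$-torsor $\fE'\to\fE$, and its function $\bar f$ is pulled back. Hence $\sigma'$ descends to $\fE$. The map of deformation spaces is smooth, so specialization commutes with $q^*$. If we present $\fE'$ and $\fE$ with the same $E_1$, both sides apply $s^!_\sigma$ to the same class on the same cone $C$.

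(4) By (3), we may assume $M=\fB$. On $\mathcal M$, the section $s/z$ is regular, is annihilated by $\sigma$, and vanishes on $X_T\times\CC$. It is $s$ at $z=1$ and the tautological section at $z=0$. The two sides are the restrictions of $(s/z)^!_\sigma\tilde\xi\in A_*(S_T\times\CC)$ to these two fibers.

(5) The base change of $\delta$ to $I\times T$ is the graph $T\to I\times T$ of $a$. So the base change of $X\times I$ is $X_T$, with $\fE'=\fE\oplus T_I$. Apply (3) to the projection $q:I\times T\to T$. The second component of $T_q\to\fE\oplus T_I$ is an isomorphism, and hence so is $\fE\to[\fE'/T_q]$. This isomorphism respects the cosections. It respects the embeddings of $\fC_{X_T/T}$ because the graph is a section of $q$.
\end{proof}

\subsection{Integral transformations by virtual cycles}\label{S3.3}
An \emph{LG correspondence} is an LG morphism $\varphi:X\to\fM\times I^n$ for $f_n$, with $\fM$ smooth and $S$ proper, together with a morphism $\st:X\to\bM$ to a projective orbifold. Examples are \eqref{ev}, the antidiagonal with $\fM=\bM=\mathrm{pt}$, and products of these. For a Deligne-Mumford stack $T$, put
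\beq\label{Phi}\Phi_X:A_*(Z_n\times T)\lra A_*(\bM\times T),\qquad\Phi_X(\xi)=\st_*\varphi^!_\sigma([\fM]\times\xi).\eeq
We write $\Phi_{g,n,\beta}$ and $\Phi_\delta$ in the first two examples. By Proposition \ref{rules} (1) and (2),
\beq\label{vanish}\Phi_X\circ f_n^!=0\quad\text{on }A_*(I^n\times T),\eeq
\beq\label{prod}\Phi_{X\times X'}=\Phi_X\circ\Phi_{X'}\quad\text{on }A_*(Z_n\times Z_{n'}\times T).\eeq

A \emph{presentation} of a Deligne-Mumford stack $W$ is a projective orbifold $P$ with an open substack $U$ and a proper surjection $\rho:U\to W$. Presentations exist by Chow's lemma and resolution of singularities. Restriction to $U$ followed by pushforward gives a surjection
\[\rho_*:A_*(P\times T)\lra A_*(W\times T).\]
If $W$ is closed in $Z_n$, then $S\times_{I^n}U$ is proper and we have the virtual cycle
\[[X\times_{I^n}U]\vloc=\varphi^!_\sigma[\fM\times U]\in A_*(S\times_{I^n}U).\]
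Its pushforward $\cK\in A_*(P\times\bM)$ is the \emph{kernel} of $X$ for the presentation. We view it as a morphism $M(P)\to M(\bM)$.

\begin{lemm}\label{kernel}
For a projective orbifold $T$ and $a\in A_*(P\times T)$, we have $(\cK\otimes1)(a)=\Phi_X(\rho_*a)$. The image of $\cK:H_*(P)\to H_*(\bM)$ does not depend on the presentation of $W$.
\end{lemm}
\begin{proof}
We have $\cK=\Phi_X[U]$, where $[U]\in A_*(W\times P)$ is the graph of $\rho$. The class $\rho_*a$ is obtained from $[U]$ by taking the product with $a$, pulling back along the diagonal of $P$, and pushing forward along $P$. Since $\Phi_X$ commutes with these operations, the formula follows. For another presentation, write $[U]=\rho'_*c$ with $c\in A_*(P'\times P)$. The formula gives $\cK=\cK'\circ c$, and the last assertion follows by symmetry.
\end{proof}

\section{Cohomological field theories in Chow motives}\label{S4}

Fix a presentation $(P,U,\rho)$ of $Z$. Its $n$-th power is a presentation of $Z^n\subset Z_n$, and all kernels in this section are taken for this presentation. In particular, we have $\cK_{g,n,\beta}:M(P)^{\otimes n}\to M(\rmgn)$. The goal of this section is the following theorem.

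\begin{theo}\label{main}
For every GLSM, there is a direct summand $\fh$ of $M(P)$ with a symmetric perfect pairing $\eta$, such that the kernels $\cK_{g,n,\beta}$ factor through morphisms
\[\Omega_{g,n,\beta}:\fh^{\otimes n}\lra M(\rmgn),\qquad2g-2+n>0.\]
These data are independent of the presentation. If $\eta^\vee\in A_*(\fh\otimes\fh)$ is the inverse of $\eta$, the following hold modulo rational equivalence.
\begin{enumerate}
\item $\Omega_{g,n,\beta}$ is equivariant for permutations of the markings.
\item For the gluing $u:\bM_{g-1,n+2}\to\rmgn$,
\[u^*\circ\Omega_{g,n,\beta}=\Omega_{g-1,n+2,\beta}\circ(1\otimes\eta^\vee).\]
\item For the gluing $u:\bM_{g_1,n_1+1}\times\bM_{g_2,n_2+1}\to\rmgn$,
\[u^*\circ\Omega_{g,n,\beta}=\sum_{\beta_1+\beta_2=\beta}(\Omega_{g_1,n_1+1,\beta_1}\otimes\Omega_{g_2,n_2+1,\beta_2})\circ(1\otimes\eta^\vee),\]
where $\eta^\vee$ is inserted at the glued markings and only finitely many terms are nonzero.
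\end{enumerate}
Under Assumption \ref{unit}, there is also $\mathbf1\in A_*(\fh)$ with the following properties.
\begin{enumerate}\setcounter{enumi}{3}
\item $\Omega_{g,n+1,\beta}\circ(1\otimes\mathbf1)=\mathrm{fg}^*\circ\Omega_{g,n,\beta}$, where $\mathrm{fg}:\bM_{g,n+1}\to\rmgn$ forgets the last marking.
\item $\Omega_{0,3,\beta}\circ(1\otimes\mathbf1)$ equals $\eta$ for $\beta=0$ and vanishes otherwise.
\end{enumerate}
\end{theo}

\subsection{The state motive}
We begin with the decomposition of the antidiagonal.

\begin{lemm}\label{diag}
There are $\Pi\in A_*(Z\times Z)$ and $\Lambda\in A_*(I\times I)$ such that
\[\delta_*(r[I])=\Pi+f_2^!\Lambda\quad\text{in }A_*(Z_2).\]
\end{lemm}
\begin{proof}
Let $I^\circ=I-Z$ and consider the morphism
\[\CC^*\times I^\circ\lra I^\circ\times I^\circ,\qquad(\lambda,y)\mapsto(y_1,y_2)=(y,\lambda\cdot\iota y).\]
It is finite, because $\lambda=-w(y_2)/w(y_1)$ and $I$ is separated. Let $\Lambda$ be the closure in $I\times I$ of the pushforward of $r[\CC^*\times I^\circ]$. The function $f_2$ pulls back to $(1-\lambda)w(y)$, whose divisor is $\{1\}\times I^\circ$. So $f_2^!\Lambda$ and $\delta_*(r[I])$ agree on $Z_2\cap(I^\circ\times I^\circ)$. The complement of this open set in $Z_2$ is $Z\times Z$, and the lemma follows by excision.
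\end{proof}

Choose $\widetilde\Pi\in A_*(P\times P)$ with $\rho_*\widetilde\Pi=\Pi$. Let $\eta\in A_*(P\times P)$ be $1/r$ times the kernel of $\delta$, viewed as a pairing on $M(P)$. Define
\[p=(1\otimes\eta)\circ(\widetilde\Pi\otimes1):M(P)\lra M(P)^{\otimes3}\lra M(P).\]
Over a component of $I$ of dimension $m$, the cycle $\widetilde\Pi$ has dimension $m$ and $\eta$ lowers dimension by $m$. So $p$ has degree zero.

\begin{prop}\label{absorb}
The kernel $\cK$ of any LG correspondence is unchanged by composition with $p$ in any one factor of $M(P)^{\otimes n}$.
\end{prop}
\begin{proof}
Consider the last factor. We have
\[\cK\circ(1^{\otimes n-1}\otimes p)=(\cK\otimes\eta)\circ(1^{\otimes n-1}\otimes\widetilde\Pi\otimes1).\]
Let $a\in A_*(P^n\times T)$ and $\xi=\rho_*a$. By Lemma \ref{kernel} and \eqref{prod}, this morphism sends $a$ to $\Phi_{X\times\delta}(\xi\times r^{-1}\Pi)$, where $\Pi$ is placed in the positions $n$ and $n+1$.

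As $\xi$ is supported over $Z^n$, we have $\xi\times f_2^!\Lambda=f_{n+2}^!(\xi\times\Lambda)$. So by Lemma \ref{diag} and \eqref{vanish}, we may replace $r^{-1}\Pi$ by $\delta_*[I]$. By Proposition \ref{rules} (5), the result is $\Phi_X(\xi)=(\cK\otimes1)(a)$.
\end{proof}

Applying this to $\delta$, we obtain
\beq\label{eta}\eta\circ(1\otimes p)=\eta=\eta\circ(p\otimes1).\eeq
The first equality gives $p^2=p$. We define the \emph{state motive} and the field theory by
\[\fh=(P,p),\qquad\eta^\vee=(p\otimes p)\widetilde\Pi,\qquad\Omega_{g,n,\beta}=\cK_{g,n,\beta}|_{\fh^{\otimes n}}.\]
By Proposition \ref{absorb}, the kernels factor through $\fh^{\otimes n}$.

Exchanging the factors of $I\times I$ turns $\delta$ into $\delta\circ\iota$, so $\eta$ is symmetric. By \eqref{eta}, $(1\otimes\eta)\circ(\eta^\vee\otimes1)=p$, which is the identity of $\fh$. Thus the morphism $\fh\to\fh^\vee$ defined by $\eta$ has a left inverse. Being its own transpose, it is an isomorphism, with inverse $\eta^\vee$.

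By \eqref{eta} and the definition of $p$, a class is annihilated by $p$ if and only if it lies in the radical of $\eta$. Hence $A_*(\fh\otimes M(T))$ is the quotient of $A_*(Z\times T)$ by the classes $\xi$ satisfying $\Phi_\delta(\xi'\times\xi)=0$ for all projective orbifolds $T'$ and all $\xi'\in A_*(Z\times T')$. This description does not involve the presentation, and $\eta$ and $\Omega$ are induced by the maps \eqref{Phi}. By the Yoneda lemma, $(\fh,\eta,\Omega)$ is independent of the choices.

\subsection{Gluing}
\begin{proof}[Proof of Theorem \ref{main} (1)--(3)]
Assertion (1) is clear from the construction. We treat (2) and (3) together, following \cite{Beh} and \cite[\S5]{AGV}.

Let $\fD$ be the stack of twisted curves with a distinguished node of the type prescribed by $u$, with ordered branches. Let $r$ be the order of this node. Locally on $\fM_{g,n}$, the smoothing parameter of a node of the stable model is $\prod t_i^{r_i}$ up to a unit. Here the $t_i$ are the smoothing parameters of the twisted nodes in the chain joining its two branches, and the $r_i$ are their orders. Hence $u^![\fM_{g,n}]$ is the pushforward of $r[\fD]$. For $\xi\in A_*(Z^n\times T)$, we obtain
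\beq\label{bd}u^*\Phi_{g,n,\beta}(\xi)=\st_*\varphi^!_\sigma(r[\fD]\times\xi).\eeq

Let $\widetilde X\to\widetilde\fM\times I^{n+2}$ be $X_{g-1,n+2,\beta}$ in case (2), and the disjoint union of the products $X_{g_1,n_1+1,\beta_1}\times X_{g_2,n_2+1,\beta_2}$ in case (3). The partial normalization $\nu:\widetilde C\to C$ defines a morphism $\fD\to\widetilde\fM$. It is a $\mu_r$-gerbe over its open and closed image, and hence is \'etale.

The curve $C$ is obtained by gluing the two new markings $\Sigma_\pm$ along an isomorphism inverting the band. We have $\nu^*\omega\ulog_C=\omega\ulog_{\widetilde C}$, and the two residue trivializations at the node differ by $-1$. Stability is checked componentwise. So by the pushout property of glued curves (cf.~\cite[\S5.2 and Appendix A]{AGV}), restriction to $\widetilde C$ is an isomorphism
\beq\label{glue}X_{g,n,\beta}\times_{\fM_{g,n}}\fD\cong\widetilde X\times_{I^2,\,\delta}I.\eeq

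Restriction is also defined on the derived stacks. It induces an isomorphism of tangent complexes, by the exact sequence
\[0\lra\nu_*\sO_{\widetilde C}(-\Sigma_+-\Sigma_-)\lra\sO_C\lra\sO_{\mathrm{node}}\lra0\]
tensored with $\TT(-\Sigma)$. Thus the two sides of \eqref{glue} have the same obstruction theory over $\widetilde\fM\times I^n$. They have the same cosection, because $\nu_*\omega_{\widetilde C}\to\omega_C$ is compatible with traces. Apply Proposition \ref{rules} (3) to $\fD\to\widetilde\fM$ on the left and to $I\to\mathrm{pt}$ on the right. Then \eqref{bd} becomes
\beq\label{anti}u^*\Phi_{g,n,\beta}(\xi)=\Phi_{\widetilde X}\bigl(\xi\times\delta_*(r[I])\bigr).\eeq
This is the counterpart of the gluing formula in \cite{CZ}. Since \eqref{glue} is of finite type, only finitely many splittings of $\beta$ contribute.

By Lemma \ref{diag} and \eqref{vanish}, the right side of \eqref{anti} equals $\Phi_{\widetilde X}(\xi\times\Pi)$, term by term. The cycle $\xi\times\Pi$ is supported over $Z^{n+2}$, so \eqref{prod} applies in case (3). Lemma \ref{kernel} now gives (2) and (3) with $\cK$ and $\widetilde\Pi$ in place of $\Omega$ and $\eta^\vee$. We conclude by Proposition \ref{absorb}.
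\end{proof}

\subsection{The unit}
Suppose Assumption \ref{unit} holds, and let $V=\bigoplus_{c=0}^dV_c$ be the weight decomposition for $\CC^*_R$. A semi-invariant for a power of $\vartheta$ has weight zero, so it is a function on $V_0$. Hence $V^{ss}=V_0^{ss}\times\bigoplus_{c>0}V_c$. The stack $I_0=[V_0^{ss}/(G/\langle J\rangle)]$ is smooth and closed in the sector of $J$, and $w$ vanishes on it. Let $\mathbf1\in A_*(\fh)$ be the image of $[I_0]\in A_*(Z)$.

\begin{proof}[Proof of Theorem \ref{main} (4) and (5)]
Define $X^+$ in the same way as $X_{g,n+1,\beta}$, except that the last marking is untwisted and $\chi_*\cP\cong\omega_C(\Sigma^+)$ with $\Sigma^+=\Sigma_1+\dots+\Sigma_n$. Let $\fM^+$ be the stack of the underlying curves. The proof of Proposition \ref{cosec} makes $\varphi^+:X^+\to\fM^+\times I^n$ an LG morphism.

Given a point of $X^+$, take the $d$-th root stack at the last marking, with gerbe $\Sigma_{n+1}=\{z=0\}$. Twist $\cP$ by $\sO(\Sigma_{n+1})$ through $\CC^*_R$, and replace $x=(x_c)$ by $(z^cx_c)$. The result is a stable LG quasimap whose last marking lands in $I_0$. Sections of the twisted bundle with values in $V_0$ along $\Sigma_{n+1}$ are the sections of
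\[(V_0)_\cP\oplus\bigoplus_{c>0}(V_c)_\cP\bigl((c-1)\Sigma_{n+1}\bigr).\]
Since $0\le c-1<d$, the derived pushforward of this bundle to $C$ is $V_\cP$. We thus have an isomorphism $X^+\cong X_{g,n+1,\beta}\times_II_0$, which respects the derived structures. It does not change the differential $w(x)$, so it respects the cosections. By Proposition \ref{rules} (3),
\[\Phi_{g,n+1,\beta}(\xi\times[I_0])=\st_*(\varphi^+)^!_\sigma([\fM^+]\times\xi).\]

Now suppose $2g-2+n>0$ or $\beta(\vartheta)>0$. A component which becomes unstable on forgetting the last marking is rational, has two other special points, and has degree zero for $\vartheta$. The bundle $\omega_C(\Sigma^+)$ is trivial on it. So the component maps to $Y$, and the coarse map is constant because $\theta$ is ample. As in \cite[\S9]{AV}, the contraction $\kappa$ of this component identifies $X^+$ with the universal curve $\pi$ over $X_{g,n,\beta}$.

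The universal curve over $\fM_{g,n}$ is \'etale over $\fM^+$. We have $R\kappa_*\sO(-\Sigma^+)=\sO(-\Sigma)$, and $R\kappa_*\omega=\omega$ compatibly with traces. Hence the obstruction theory and the cosection of $X^+$ are pulled back by $\pi$, and
\beq\label{forget}(\varphi^+)^!_\sigma([\fM^+]\times\xi)=\pi^*\varphi^!_\sigma([\fM_{g,n}]\times\xi).\eeq
A twisted curve maps with degree one onto its stable model, so \eqref{forget} gives (4). For $(g,n)=(0,2)$ and $\beta(\vartheta)>0$, it gives the vanishing in (5), because $\pi_*\pi^*=0$.

Finally let $(g,n)=(0,2)$ and $\beta(\vartheta)=0$. Trivialize $\omega_C(\Sigma_1+\Sigma_2)$ by the form with residues $1$ and $-1$. A point of $X^+$ is then a map $[\PP^1/\mu_r]\to Y$ with constant coarse map. So $\beta=0$ and $X^+$ is the universal gerbe over $I$, which has degree $1/r$. It maps to $I^2$ through $\delta$. It is unobstructed, so its cosection is $\bar f_2$, as for $\delta$. Hence $\Phi_{0,3,0}(\xi\times[I_0])=\Phi_\delta(r^{-1}\xi)$, which proves (5).
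\end{proof}

\section{Comparison}\label{S5}

In this section, we identify the realization of $\fh$ with the state space. For a singularity, we then identify the realization of $\Omega$ with $\Omega\KL$.

\subsection{The state space}
Let $I_\le=\{\re w\le0\}$ and $I_\ge=\{\re w\ge0\}$. By Poincar\'e duality, $\cH=\varinjlim H_*(W\cap I_\le)$. Let $\cH'=\varinjlim H_*(W\cap I_\ge)$. The inclusions of $Z$ give maps $j:H_*(Z)\to\cH$ and $j':H_*(Z)\to\cH'$.

\begin{theo}\label{betti}
For every GLSM, $j\rho_*:H_*(P)\to\cH$ induces an isomorphism $H_*(\fh)\cong\cH$.
\end{theo}
\begin{proof}
By \eqref{eta}, $H_*(\fh)$ is the quotient of $H_*(P)$ by the radical of $\eta$. We will show that $\eta$ is pulled back from a perfect pairing of $\cH$ and $\cH'$ along two surjections.

\emph{Step 1: the pairing.} Let $f$ be a holomorphic function on a complex orbifold $M$, and let $M_\le=\{\re f\le0\}$. Away from the critical locus, $M_\le$ is locally a half space. The local cohomology of a half space vanishes along closed subsets of its boundary. So for closed $B\subset\{\re f\ge0\}$, the map
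\beq\label{lift}H^*_{B\cap M_\le\cap\mathrm{Crit}f}(M_\le)\lra H^*_{B\cap M_\le}(M_\le)\eeq
is an isomorphism. For $b\in H^*_B(M)=H_*(B)$, we let $\loc_f(b)$ be the unique lift of $b|_{M_\le}$.

In particular, we have $\loc_w:\cH'\to H^*_K(I_\le)$. By \eqref{lift}, it is the limit of the restrictions
\[H^*(W,W-I_\ge)\lra H^*(W\cap I_\le,W-I_\ge).\]
Both $H^*(W)$ and $H^*(W\cap I_\le)$ have limit $H^*(K)$. So $\loc_w$ is an isomorphism by the five lemma. As $K$ is compact, $H^*_K(I_\le)$ is Verdier dual to $\cH$. Hence
\[\langle v,v'\rangle=\deg\bigl(v\cap\loc_w(v')\bigr)\]
is a perfect pairing of $\cH$ and $\cH'$.

\emph{Step 2: the diagonal.} We apply $\mathrm{id}\times\iota$ to $I\times I$. This turns $\delta$ into the diagonal $\Delta$ and $f_2$ into $f=w\boxplus(-w)$. Let $\tau$ be the class dual to $\Delta_*[I]$, with support on the diagonal. Note that $I_\le\times I_\ge\subset\{\re f\le0\}$. We claim that
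\beq\label{tau}\langle v,v'\rangle=\pm\deg\bigl((v\times v')\cap\loc_f(\tau)\bigr),\eeq
with a sign depending only on the degrees. Indeed, the slant product of $\tau$ with $v'$ is the Poincar\'e dual of $v'$, up to sign. So the slant product of $\loc_f(\tau)$ with $v'$ is a lift of $\pm v'|_{I_\le}$ supported on $K$. It equals $\pm\loc_w(v')$ by uniqueness.

\emph{Step 3: the algebraic pairing.} We claim that for $T\to\{f=0\}$, the cycle $\Delta^!_{dw}[T]$ has class $[T]\cap\loc_f(\tau)$ in the homology of the preimage of $K\times K$ in $T$.

Let $\mathcal N$ be a tubular neighborhood of $\Delta$. It is a complex orbifold, \'etale over $I\times I$, in which $I$ is embedded. Its Thom class pushes forward to $\tau$. By the uniqueness in \eqref{lift}, we may work on $\mathcal N$.

The deformation $\mathcal M$ of $\mathcal N$ to the normal bundle $T_I$ carries the function $f/z$ and the Thom class $\tilde\tau$ of $I\times\CC$. The class $\loc_{f/z}(\tilde\tau)$ is supported on $K\times\CC$. By uniqueness, it restricts to $\loc_f(\tau)$ at $z=1$. At $z=0$, the function is $\sigma=dw$ on $T_I$. Let $s$ be the tautological section. On $\{\re\sigma\le0\}$, the sections $s-c\sigma^*$ for $0\le c\le1$ vanish only on the zero section, and for $c>0$ only over $K$. So the restriction to $z=0$ is $e(T_I,s-\sigma^*)$, again by uniqueness.

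Now cap $\loc_{f/z}(\tilde\tau)$ with the fundamental class of the deformation space of $T\times_{I^2}\mathcal N$, and restrict to $z=0$ and $z=1$. The claim follows from Lemma \ref{koszul} (3). Taking $T=U\times U$ and using \eqref{tau} and the projection formula, we obtain
\beq\label{pair}\eta(a,b)=\pm r^{-1}\langle j\rho_*a,\ j'\iota_*\rho_*b\rangle\qquad\text{for }a,b\in H_*(P).\eeq

\emph{Step 4: surjectivity.} The class of a cycle $f^!\Lambda$ is a multiple of the pullback by $f$ of the generator of $H^2_{\{0\}}(\CC)$. This generator restricts to zero on a closed half plane, so $\loc_f(f^!\Lambda)=0$. By Lemma \ref{diag} and the K\"unneth formula for $P\times P$,
\[r\,\loc_f(\tau)=\sum_k\loc_f(a_k\times b_k),\qquad a_k\in\rho_*H_*(P),\quad b_k\in H_*(Z).\]
On $I_\le\times I_\ge$, lifts from support $Z\times Z$ to support $K\times K$ are unique, by \eqref{lift} and the K\"unneth formula. So $\loc_f(a_k\times b_k)$ restricts to $\pm\loc_w(a_k)\times\loc_{-w}(b_k)$.

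It follows from \eqref{tau} that a class $v\in\cH$ orthogonal to all $j'a_k$ is orthogonal to $\cH'$, and hence is zero. Thus $j'\rho_*$ is surjective. The same argument for $-w$ shows that $j\rho_*$ is surjective, and so is $j'\iota_*\rho_*=\iota_*j\rho_*$. By \eqref{pair}, the radical of $\eta$ is the kernel of $j\rho_*$.
\end{proof}

\subsection{The FJRW theory}\label{S5.2}
From now on, $(w,G)$ is a singularity as in \S\ref{S1}. Then $\beta=0$ and $I=\bigsqcup_\gamma[\CC^{N_\gamma}/(G/\langle\gamma\rangle)]$. Let $Z_\gamma=w_\gamma^{-1}(0)$. If $N_\gamma\ge2$, the weighted blowup $U_\gamma$ of $Z_\gamma$ is a line bundle over the smooth hypersurface $Q_\gamma=\PP Z_\gamma$, and we let $P_\gamma$ be its projective completion. If $N_\gamma\le1$, we let $U_\gamma=P_\gamma$ be a point. The union of these is the \emph{standard presentation} of $Z$.

As in \cite[\S2.1]{CKL}, we represent $\cH_\gamma$, through $j$, by the $G$-invariant classes in $H_{N_\gamma}(Z_\gamma)$ which are cones over primitive classes of $Q_\gamma$. In a narrow sector we use the class of the point. The Thom-Sebastiani map is the cross product followed by pushforward (cf.~\cite[\S2.5]{KLq}). For a spin curve with $V_\cP=\bigoplus_iL_i$, put $D=-\sum_i\chi(C,L_i)$.

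\begin{theo}\label{compare}
On $\cH_{\gamma_1}\otimes\cdots\otimes\cH_{\gamma_n}$, the map $\Omega\KL_{g,n}$ is $(-1)^D|G|^{1-2g}$ times the realization of $\Omega_{g,n}$.
\end{theo}
\begin{proof}
Let $S\subset X$ be the moduli stacks of type $(\gamma_1,\dots,\gamma_n)$. Let $S\urig\subset X\urig$ be their finite \'etale covers given by rigidifications at the markings, and put $B=\prod_j\CC^{N_{\gamma_j}}$.

We recall the data of \cite[\S4.2]{PV} and \cite[\S2.3]{CKL}. There is a resolution $[M\to F]$ of $R\pi_*V_\cP$ on $S\urig$, and a surjection $M\to S\urig\times B$ representing the evaluation. Let $\mathbf q:M\to B$ be its second component. The pullback $E$ of $F$ to $M$ has a section $s$ with zero locus $X\urig$. It also has a $\CC^*_R$-equivariant cosection $\sigma_1$ with $\sigma_1\circ s=\mathbf q^*f_n$, whose zero locus in $X\urig$ is $S\urig$. So $X\urig\to S\urig\times B$ is an LG morphism. Its obstruction theory is $R\pi_*V_\cP(-\Sigma)$, as in Proposition \ref{cosec}.

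Let $\sigma$ be the cosection of Proposition \ref{cosec}. Each $(1-t)\sigma+t\sigma_1$ is equivariant and satisfies Definition \ref{LG}. Since $(X\urig-S\urig)/\CC^*_R$ is proper, the values of $t$ for which its zero locus lies in $S\urig$ form a Zariski open set $O\subset\CC$ containing $0$ and $1$. A Chow class on a product with $O$ has the same restriction to all fibers. Hence $\sigma$ and $\sigma_1$ give the same localized pullback.

Let $v_j\in\cH_{\gamma_j}$, and let $v$ be the image of $v_1\times\cdots\times v_n$ in the homology of $\{f_n=0\}\subset B$. The $v_j$ are pulled back from classes $\rho_*a_j$ with $a_j\in H_*(P)$. Let $\alpha\in H^*(P^n)$ be dual to $a_1\times\cdots\times a_n$. The realization of $\Omega_{g,n}$ takes $(v_j)$ to $\st_*c$, where $c\in H_*(S)$ is the pushforward of $[X\times_{I^n}U^n]\vloc\cap\alpha$.

The map $S\urig\times B\to\fM_{g,n}\times I^n$ is \'etale. By Proposition \ref{rules} (3) and (4), the virtual cycle pulls back over $S\urig$ to $s^!_{\sigma_1}[M\times_{I^n}U^n]$. By Lemma \ref{koszul} (3) and the projection formula, $c$ therefore pulls back to
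\beq\label{class}\mathbf q^*v\cap e(E,s-\sigma_1^*)\in H_*(S\urig).\eeq

The class of Kiem and Li is defined as follows (cf.~\cite[Theorem 3.2]{KLq} and \cite[\S4]{CKL}). One writes $\mathbf q^*v$ as the sum of a class on the zero locus of $\sigma_1$ and the pushforward of a class from a blowup on which $\sigma_1$ is divisorial. One then caps the first with $e(E,s)$ and the second with the right side of \eqref{euler}. By \eqref{euler} and the projection formula, the result is \eqref{class}.

Finally, $\Omega\KL_{g,n}(v_1,\dots,v_n)$ is $(-1)^D$ times the pushforward of this class, divided by the degree of $S\urig\to\rmgn$. As $S\to\rmgn$ has degree $|G|^{2g-1}$ when $S$ is nonempty, the theorem follows.
\end{proof}

The normalization in \cite{FJR} has a further factor $|G|^g$, which is not displayed in \cite{CKL}. Gluing a node of type $\gamma$ increases $D$ by $N_\gamma$ and decreases $1-g$ by one. So $(-1)^D|G|^{1-g}\Omega_{g,n}$, whose realization is $|G|^g\Omega\KL_{g,n}$, satisfies Theorem \ref{main} for the pairing $(-1)^{N_\gamma}|G|\,\eta$.

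\begin{coro}\label{tate}
Let $w$ be invertible, i.e.\ a sum of $N$ monomials, and let $G$ be its maximal diagonal symmetry group. Then $\fh$ is a sum of Tate motives. Hence the FJRW theory lifts to a cohomological field theory $\cH^{\otimes n}\to A^*(\rmgn)$ on the whole state space.
\end{coro}
\begin{proof}
The monomials of $w$ form a basis of the characters of $(\CC^*)^N/G$. So for a torus orbit $O\subset\CC^N$, those which do not vanish on $O$ are part of a system of coordinates on the torus $O/G$. It follows that the coarse space of $Z$ is stratified by open subsets of affine spaces. By excision, $A_*(Z)\otimes A_*(Z)\to A_*(Z\times Z)$ is surjective. We may therefore take $\widetilde\Pi$ to be a sum of products of cycles, and then $p$ factors through a sum of Tate motives. By Theorem \ref{betti}, $A_*(\fh)\cong\cH$.
\end{proof}

\section{Algebraicity of the FJRW classes}\label{S6}

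The goal of this section is to prove the following, for an arbitrary singularity $(w,G)$.

\begin{theo}\label{alg}
The image of $\Omega\KL_{g,n}:\cH^{\otimes n}\to H^*(\rmgn)$ consists of classes of algebraic cycles. In particular, $\Omega\KL_{g,n}$ vanishes on $\bigotimes_j\cH_{\gamma_j}$ when $\sum_jN_{\gamma_j}$ is odd.
\end{theo}

We use the following theorem as an input.

\begin{theo}\label{hodge}\cite{OAI}
Every rational Hodge class on a complex abelian variety with complex multiplication is a rational combination of classes of algebraic cycles.
\end{theo}

We say that a class in $H_*(W)$ has \emph{CM origin} if it is a sum of images of classes in $H_*(A)$ under algebraic cycles on $A\times W$, where each $A$ is a CM abelian variety or a point. The first assertion of Theorem \ref{alg} follows from Propositions \ref{origin} and \ref{mink} below. The second follows from the first, because the degree of the class has the parity of $\sum_jN_{\gamma_j}$ (cf.~\cite[\S3.2]{CKL}).

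For the first proposition we degenerate the kernels. Degeneration and monodromy are used in a similar spirit for Gromov-Witten classes in \cite{ABPZ,MR}.

\begin{prop}\label{origin}
Every FJRW class has CM origin.
\end{prop}
\begin{proof}
Fix $\gamma_1,\dots,\gamma_n$, and let $\mathcal V\subset H_*(\rmgn)$ be the space of FJRW classes of this type. By Theorems \ref{betti} and \ref{compare}, it is the image of the kernel for the standard presentation.

\emph{Step 1: a deformation.} Write $w=\sum_kc_kx^{m_k}$. Choose integers $h_k$ such that $m_k\mapsto h_k$ is not the restriction of an affine function on any affinely dependent set of exponents. This excludes only finitely many proper linear subspaces. Let
\[w_t=\sum_kc_kt^{h_k}x^{m_k}.\]
The set $C_0$ of $t\in\CC^*$ for which $w_t$ has an isolated singularity is Zariski open and contains $1$.

The stacks $S$ and $X$ do not depend on $t$, and $X\times C_0\to\fM_{g,n}\times I^n\times C_0$ is an LG morphism whose cosection vanishes on $S\times C_0$. So for a family of presentations over an open subset of $C_0$, the kernels are the Gysin restrictions of a single cycle. The standard presentations form a smooth proper family over $C_0$. Their kernels thus define a morphism from a local system to the constant system $H_*(\rmgn)$. Hence the image is $\mathcal V$ for all $t\in C_0$. By Lemma \ref{kernel}, we may compute $\mathcal V$ from any presentation of $\prod_jw_{t,\gamma_j}^{-1}(0)$ for a general $t$.

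\emph{Step 2: toric presentations.} Let $O=\prod_jO_j$ be a torus orbit in $B=\prod_j\CC^{N_{\gamma_j}}$. Its closure $\bar O$ is a vector space. Consider the nonzero polynomials among the $F_j=w_t|_{O_j}$ as functions on the torus $O\times\CC^*$. Choose a smooth projective toric compactification of this torus which dominates $\PP(\bar O\oplus\CC)\times\PP^1$ and whose fan refines the normal fans of the Newton polytopes of the $F_j$. Let $\cR$ be the closure of the common zero locus of the $F_j$.

A toric orbit over $t=0$ corresponds to a cone on whose interior $t$ has positive weight. The monomials in the initial form of $F_j$ for this cone have equal weight, so $h$ is affine on their exponents. These exponents are therefore affinely independent. Different $F_j$ involve different variables apart from $t$. After dividing by monomials, the equations on the orbit thus take the form
\beq\label{strata}1+\sum_kc_{jk}\xi_{jk}=0,\qquad c_{jk}\neq0,\eeq
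where the characters $\xi_{jk}$, for all $j$ and $k$ together, are linearly independent.

The equations \eqref{strata} have independent differentials. So near the fiber $\cR_0$, the variety $\cR$ is smooth and transversal to the orbits, and $\cR_0$ is stratified by the varieties \eqref{strata}. After a translation and an isogeny of the orbit, the $c_{jk}\xi_{jk}$ become the $l$-th powers of distinct coordinates for some $l$. Hence each stratum has a finite cover which is open in a product $F$ of Fermat varieties and a projective space.

All classes on $F$ have CM origin. Indeed, the inductive structure of Fermat varieties \cite{SK} reduces this to products of Fermat curves, whose Jacobians have complex multiplication. The group $H_*(F)$ surjects onto the lowest weight part of the Borel-Moore homology of the stratum. The closure of the graph lifts this map to any closed union of strata in which the given one is open. Lowest weight parts are right exact for excision. By induction on the strata, the lowest weight part of $H_*(\cR_0)$ has CM origin.

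We now resolve the singularities of $\cR$, without changing it near $\cR_0$, and discard the components which do not dominate $\PP^1$. By the strictness of morphisms of mixed Hodge structures \cite{Del}, the whole image of $H_*(\cR_0)\to H_*(\cR)$ has CM origin. For general $t$, the fiber $\cR_t$ is smooth and projective. Its open part over $\bar O$ is proper over $\prod_jw_{t,\gamma_j}^{-1}(0)$ and covers the part lying in $O$. As $O$ varies, these fibers form a presentation.

\emph{Step 3: specialization.} Extend the family of kernels of the $\cR_t$ to a cycle $\overline\cK$ on $\cR\times\rmgn$. The map $\cK_t:H^*(\cR_t)\to H_*(\rmgn)$ is invariant under monodromy. The monodromy is semisimple, and its invariants are the restrictions of classes $\alpha\in H^*(\cR)$ (cf.~\cite[II, 4.1.1 and 4.2.6]{Del}). So the image of $\cK_t$ consists of the classes
\[\cK_t(\alpha|_{\cR_t})=\overline\cK([\cR_t]\cap\alpha)=\overline\cK([\cR_0]\cap\alpha).\]
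These have CM origin by Step 2, and they span $\mathcal V$ by Step 1.
\end{proof}

For the second proposition we use the good reduction of $\rmgn$ together with Minkowski's theorem, as in \cite{BE}.

\begin{prop}\label{mink}
Every class of CM origin on $\rmgn$ is algebraic.
\end{prop}
\begin{proof}
Let $\bM=\rmgn\times\rmgn$. The algebraic classes in $H^{2k}(\bM)$ are spanned by cycles defined over $\overline\QQ$. So $\mathrm{Gal}(\overline\QQ/\QQ)$ acts on their span through a finite quotient. For every prime $\ell$, this span embeds equivariantly in $H^{2k}(\bM_{\overline\QQ},\QQ_\ell(k))$. The latter is unramified outside $\ell$, because the stack $\bM$ is smooth and proper over $\ZZ$ (cf.~\cite[\S3]{BE}). The action is thus unramified at all primes, and hence trivial by Minkowski's theorem. In particular, the involution $F_\infty$ of cohomology induced by complex conjugation of the points of $\bM$ acts on these classes by $(-1)^k$.

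Let $H\subset H^k(\rmgn)$ be the image of $H^i(A)$ under a homogeneous algebraic cycle, where $A$ is a CM abelian variety. Polarizable Hodge structures are semisimple. So the Hodge classes in $H$ and in $H\otimes H$ lift to Hodge classes on $A$ and on $A\times A$. They are algebraic by Theorem \ref{hodge}.

The Mumford-Tate group of $H$ is a torus. Let $x\in H_\CC$ be an eigenvector for it, and let $(a,b)$ be the Hodge type of $x$. A polarization pairs $x$ nontrivially with $\bar x$. So the torus acts on $x\otimes\bar x$ by the multiplier of the polarization, and $x\otimes\bar x$ is a complex combination of Hodge classes in $H\otimes H$. By the above, extending $F_\infty$ linearly over $\CC$,
\[F_\infty x\otimes F_\infty\bar x=(-1)^k\,x\otimes\bar x.\]
Hence $F_\infty x$ is a nonzero multiple of $x$. But $F_\infty x$ has type $(b,a)$, so $a=b$. As the eigenvectors span $H_\CC$, every class in $H$ is a Hodge class, and is therefore algebraic.
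\end{proof}

\begin{thebibliography}{99}
\bibitem{AGV} D. Abramovich, T. Graber and A. Vistoli, \emph{Gromov-Witten theory of Deligne-Mumford stacks}, Amer. J. Math. 130 (2008).
\bibitem{AV} D. Abramovich and A. Vistoli, \emph{Compactifying the space of stable maps}, J. Amer. Math. Soc. 15 (2002).
\bibitem{ABPZ} H. Arg\"uz, P. Bousseau, R. Pandharipande and D. Zvonkine, \emph{Gromov-Witten theory of complete intersections via nodal invariants}, J. Topol. 16 (2023).
\bibitem{Beh} K. Behrend, \emph{Gromov-Witten invariants in algebraic geometry}, Invent. Math. 127 (1997).
\bibitem{BF} K. Behrend and B. Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).
\bibitem{BM} K. Behrend and Yu. Manin, \emph{Stacks of stable maps and Gromov-Witten invariants}, Duke Math. J. 85 (1996).
\bibitem{BE} T. van den Bogaart and B. Edixhoven, \emph{Algebraic stacks whose number of points over finite fields is a polynomial}, Progr. Math. 239 (2005).
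\bibitem{CZ} Y. Cao and G. Zhao, \emph{Quasimaps to quivers with potentials}, arXiv:2306.01302.
\bibitem{CKLt} H.-L. Chang, Y.-H. Kiem and J. Li, \emph{Torus localization and wall crossing for cosection localized virtual cycles}, Adv. Math. 308 (2017).
\bibitem{CKL} H.-L. Chang, Y.-H. Kiem and J. Li, \emph{Algebraic virtual cycles for quantum singularity theories}, arXiv:1806.00216.
\bibitem{CLL} H.-L. Chang, J. Li and W.-P. Li, \emph{Witten's top Chern class via cosection localization}, Invent. Math. 200 (2015).
\bibitem{CFGKS} I. Ciocan-Fontanine, D. Favero, J. Gu\'er\'e, B. Kim and M. Shoemaker, \emph{Fundamental factorization of a GLSM, Part I: Construction}, arXiv:1802.05247.
\bibitem{Del} P. Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES 40 (1971) and 44 (1974).
\bibitem{FJR} H. Fan, T. Jarvis and Y. Ruan, \emph{The Witten equation, mirror symmetry, and quantum singularity theory}, Ann. of Math. 178 (2013).
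\bibitem{FJRg} H. Fan, T. Jarvis and Y. Ruan, \emph{A mathematical theory of the gauged linear sigma model}, Geom. Topol. 22 (2018).
\bibitem{FK} D. Favero and B. Kim, \emph{General GLSM invariants and their cohomological field theories}, arXiv:2006.12182.
\bibitem{KLc} Y.-H. Kiem and J. Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).
\bibitem{KLq} Y.-H. Kiem and J. Li, \emph{Quantum singularity theory via cosection localization}, arXiv:1806.00116.
\bibitem{KP} Y.-H. Kiem and H. Park, \emph{Cosection localization via shifted symplectic geometry}, arXiv:2504.19542.
\bibitem{KKP} B. Kim, A. Kresch and T. Pantev, \emph{Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra 179 (2003).
\bibitem{KM} M. Kontsevich and Yu. Manin, \emph{Gromov-Witten classes, quantum cohomology, and enumerative geometry}, Comm. Math. Phys. 164 (1994).
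\bibitem{Kr} A. Kresch, \emph{Cycle groups for Artin stacks}, Invent. Math. 138 (1999).
\bibitem{Man} C. Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom. 21 (2012).
\bibitem{MR} D. Maulik and D. Ranganathan, \emph{Gromov-Witten theory, degenerations, and the tautological ring}, preprint (2025).
\bibitem{OAI} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint (September 2026), github.com/openai/math.
\bibitem{PV} A. Polishchuk and A. Vaintrob, \emph{Matrix factorizations and cohomological field theories}, J. Reine Angew. Math. 714 (2016).
\bibitem{STV} T. Sch\"urg, B. To\"en and G. Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).
\bibitem{SK} T. Shioda and T. Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. 31 (1979).
\bibitem{To} B. To\"en, \emph{On motives for Deligne-Mumford stacks}, Int. Math. Res. Not. (2000), no. 17.
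\end{thebibliography}

\end{document}
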